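\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{expl}[equation]{Example}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Frob}{Frob}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
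\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\Kb}{\overline K}

\begin{document}

\title[Rational curves through the points of elliptic K3 surfaces]{Rational curves through the points of elliptic K3 surfaces over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 2005, F.~Bogomolov and Yu.~Tschinkel proved that every point of a Kummer surface over $\overline{\FF}_p$ lies on a rational curve.

We establish this property, for $p\geq5$, on all K3 surfaces over $\overline{\FF}_p$ which carry a pencil of curves of genus one, and hence on all those of Picard number at least $5$. A single rational curve can even be made to pass through any finite set of points in the smooth members of the pencil. The result applies to supersingular K3 surfaces of every Artin invariant.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

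\subsection{History of the problem}

In 1981, F.~Bogomolov suggested that every algebraic point of a K3 surface over a finite field or a number field lies on a rational curve (cf.\ the introduction of \cite{BT05}). Over an uncountable field this property would force the surface to be uniruled. Most K3 surfaces are not uniruled, so the question is an arithmetic one.

Much has been learned since about the existence of rational curves. In 2000, F.~Bogomolov and Yu.~Tschinkel \cite{BT00} produced infinitely many of them on elliptic K3 surfaces in characteristic zero. S.~Tayou \cite{Ta} did the same in characteristic $p\geq 5$, and X.~Chen, F.~Gounelas and C.~Liedtke \cite{CGL} completed the case of arbitrary K3 surfaces in characteristic zero. These constructions give no control on the points through which the curves pass.

In 2005, F.~Bogomolov and Yu.~Tschinkel \cite{BT05} answered the question for Kummer surfaces over $\overline{\FF}_p$, $p$ odd. They showed that a curve generating an abelian variety covers all its points once it is multiplied by all integers (see also \cite{Po}). Their method needs an abelian surface dominating the K3 surface, and this forces the Picard number to be at least $18$.

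A second source of examples is the conjecture of M.~Artin, A.~Rudakov, I.~Shafarevich and T.~Shioda that supersingular K3 surfaces are unirational. For odd $p$, T.~Shioda \cite{Sh} proved it for Kummer surfaces, that is, for Artin invariants $1$ and $2$. D.~Bragg and M.~Lieblich \cite{BL} found an obstruction to a strategy that had been proposed for the general case.

Here we answer the question over finite fields for all elliptic K3 surfaces in characteristic at least $5$. The following theorem is proved in Section~\ref{sec:proof}.

\begin{thm}\label{thm:main}
Let $p\geq5$, let $X$ be a K3 surface over $k=\overline{\FF}_p$, and let $f:X\to\PP^1$ be a fibration in curves of genus one, with or without a section.
\begin{enumerate}
\item Every point of $X(k)$ lies on a rational curve.
\item Every finite set of points lying on smooth fibres of $f$ is contained in one irreducible rational curve.
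\end{enumerate}
\end{thm}

\begin{cor}\label{cor:main}
Let $X$ be one of the following surfaces over $\overline{\FF}_p$, $p\geq5$: a K3 surface of Picard number at least $5$, a supersingular K3 surface of any Artin invariant, or an Enriques surface. Then every point of $X$ lies on a rational curve, and any two points are joined by a chain of rational curves.
\end{cor}

\begin{expl}
The planes through a line cut out a pencil of cubics on any smooth quartic surface containing that line. The theorem therefore applies to all such quartics. They depend on $18$ moduli, while Kummer surfaces depend on $3$.
\end{expl}

\begin{rem}
We do not settle the question for all K3 surfaces over finite fields. The characteristics $2$ and $3$ are left out, and so are the surfaces without a genus one fibration, whose Picard number is at most $4$. For supersingular surfaces we prove the consequence of unirationality stated above, and not unirationality itself.
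\end{rem}

\subsection{The geometric side}

A genus one fibration gives rational self-maps of the surface, which act on each fibre as a multiplication. They send horizontal rational curves to rational curves. As in work on the density of rational points \cite{BT98,BT00}, we use two fibrations in turn.

In Section~\ref{sec:second} we show that $X$ is dominated by a K3 surface with two fibrations $f$ and $g$. The multiplications along $f$ allow us to replace a point by its translate under any point of the fibre whose order avoids finitely many primes (Lemma~\ref{lem:move}). The point to be reached is then free to move on a curve. In Section~\ref{sec:rank} we prove that the rational multisections of $g$ generate a group of infinite rank, unless the surface is dominated by an abelian surface.

\subsection{The arithmetic side}

It remains to find a position of the moving point at which it is a multiple, in its fibre of $g$, of a point on one of these multisections. This is a problem on primitive points in the sense of S.~Lang and H.~Trotter \cite{LT}. Its version for function fields was studied by C.~Hall and J.~F.~Voloch \cite{HV}.

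For a single point the large primes cause a well-known difficulty. In Section~\ref{sec:prim} we avoid it with the idea of R.~Gupta and M.~R.~Murty \cite{GM84,GM86} and of D.~R.~Heath-Brown \cite{HB}: among many independent candidates, only a bounded number can fail. Two classical counting lemmas are recalled in the appendix.

\section{Preliminaries on genus one fibrations}\label{sec:prel}

\subsection{Notation}

Throughout, $k=\overline{\FF}_p$ with $p\geq5$, and points are $k$-points unless we say otherwise. A \emph{rational curve} is an integral closed curve whose normalization is $\PP^1$. We put $K=k(\PP^1)$, fix an algebraic closure $\Kb$ and write $\Gal(K)=\Aut(\Kb/K)$. For an abelian variety $A$, the groups $A[M]$ and $T_\ell A$ are formed with geometric points, also at the prime $p$. We put $V_\ell A=T_\ell A\otimes\QQ$.

A \emph{fibration} on a K3 surface $X$ is a morphism $f:X\to\PP^1$ whose generic fibre $X_\eta$ is a smooth curve of genus one. Let $F$ be the class of a fibre. The \emph{index} of $f$ is the positive generator of $F\cdot\NS(X)$. We denote by $U_f$ the union of the smooth fibres and by $\cJ_f$ their relative Jacobian. Thus $U_f$ is a torsor under the elliptic scheme $\cJ_f$. A \emph{multisection} is an integral curve which dominates $\PP^1$.

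We use the following standard facts (cf.\ \cite[Chapter V]{CD}, \cite[Chapters 2, 8 and 11]{Hu}).

\begin{itemize}
\item[(F1)] The class $F$ is primitive and no fibre is multiple. There are at most $24$ singular fibres, and their components are rational curves. The $j$-invariant has degree at most $24$. Every primitive isotropic class in the closure of the positive cone is sent to the fibre class of a fibration by a product of reflections in classes of square $-2$.

\item[(F2)] The minimal model $J$ of the Jacobian $J_\eta$ of $X_\eta$ is a K3 surface. The torsors under $J_\eta$ which are locally trivial on $\PP^1$ for the \'etale topology form a torsion group $\Sha(J)\simeq\Br(J)$, which contains the class $[X]$ of $X_\eta$. The minimal model of any such torsor is a K3 surface with the same singular fibres as $J$. Its index is a multiple of the order of its class. If $J$ has Picard number $\rho<22$, then $\Br(J)$ contains $(\QQ_\ell/\ZZ_\ell)^{22-\rho}$ for $\ell\neq p$. If $\rho=22$, then $\Br(J)$ is isomorphic to the additive group of $k$ \cite{Ar,Mi}.

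\item[(F3)] Let $m$ be prime to the index and let $X'$ be the torsor of class $m[X]$. Then $X'$ is a fine moduli space of sheaves on $X$ with Mukai vector $(0,F,m)$. The universal sheaf gives a derived equivalence over $\PP^1$ \cite{LO}. It induces an isometry
\[
\ZZ\oplus\NS(X')\oplus\ZZ\longrightarrow\ZZ\oplus\NS(X)\oplus\ZZ
\]
for the quadratic form $(r,c,s)^2=c^2-2rs$. This isometry sends $(0,0,1)$ to $(0,F,m)$, and it sends $0\oplus\ZZ F'\oplus\ZZ$ onto $0\oplus\ZZ F\oplus\ZZ$.
\end{itemize}

\subsection{The three types of fibrations}

Suppose that the $j$-invariant of $f$ is constant. Then $J_\eta$ is the twist of an elliptic curve $E_0$ over $k$ by a character $\Gal(K)\to\Aut(E_0)$. The image $\mu$ of this character is cyclic, of order dividing $4$ or $6$. Let $C\to\PP^1$ be the corresponding Galois cover. The surface $C\times E_0$ dominates the K3 surface $J$ separably, so it has a nonzero regular $2$-form. Hence $C$ has genus at least $1$.

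\begin{defi}
A fibration is of \emph{type I} if its $j$-invariant is not constant. When $j$ is constant, it is of \emph{type II} if $C$ has genus at least $2$, and of \emph{type III} if $C$ has genus $1$.
\end{defi}

In type I we put $\cO=\ZZ$. In the other types we choose an imaginary quadratic order $\cO\subset\End(E_0)$ which commutes with $\mu$. If $\#\mu\geq3$ we take $\ZZ[\mu]$. Otherwise any such order will do, and one exists because $E_0$ is defined over a finite field. In every case $\cO$ acts on $\cJ_f$.

\subsection{The multiplications along a fibration}

Choose a line bundle $H$ on $X$ of degree $d\geq2$ on the fibres. Let $\theta=\theta_f:U_f\to\cJ_f$ send a point $x$ to the divisor class $dx-H$ on its fibre. We have $\theta(x+z)=\theta(x)+dz$ for $z$ in the Jacobian of that fibre. For $a\in\cO$ we define
\begin{equation}\label{eq:phi}
\varphi_a:U_f\longrightarrow U_f,\qquad \varphi_a(x)=x+a\,\theta(x).
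\end{equation}
If $R$ is a rational multisection, then so is the closure $R_a$ of $\varphi_a(R\cap U_f)$.

\begin{lem}\label{lem:move}
Let $x_1,\dots,x_s\in U_f$, and let $N_0$ be a positive multiple of $d$ which kills all the $\theta(x_j)$. For each $j$, let $u_j$ be a point of order prime to $N_0$ in the Jacobian of the fibre through $x_j$. If the points $x_j+u_j$ all lie on one rational curve, then so do the points $x_j$.
\end{lem}

\begin{proof}
Let $R$ be that curve. It meets a smooth fibre, so it is a multisection. By the Chinese remainder theorem there is an integer $a$ divisible by $N_0$ such that $1+da$ kills all the $u_j$. Then
\[
\varphi_a(x_j+u_j)=x_j+a\,\theta(x_j)+(1+da)u_j=x_j ,
\]
and the curve $R_a$ contains the $x_j$.
\end{proof}

\section{Construction of a second fibration}\label{sec:second}

In this section we replace $X$ by another torsor under the same Jacobian. Two fibrations are called \emph{distinct} if their fibre classes are. By the Hodge index theorem, each of them is then nonconstant on the smooth fibres of the other.

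\begin{prop}\label{prop:second}
Let $f$ be a fibration on a K3 surface $X$. There exist a K3 surface $Y$ with two distinct fibrations $f'$ and $g$, and a finite surjective morphism $U_{f'}\to U_f$ over $\PP^1$.
\end{prop}

We first find a numerical condition satisfied by a surface with only one fibration.

\begin{lem}\label{lem:unique}
Suppose that a K3 surface $Y$ has exactly one fibration, with fibre class $F$ and index $\delta$. If $H\in\NS(Y)$ satisfies $H\cdot F=\delta$, then $H^2/2\equiv-1\pmod\delta$.
\end{lem}

\begin{proof}
Put $a=H^2/2$ and $e=\gcd(a,\delta)$. The sublattice $\ZZ H\oplus\ZZ F$ is primitive, because $\delta$ is the index and $F$ is primitive. The class $G=(\delta H-aF)/e$ is therefore primitive. It is isotropic and $G\cdot F>0$. By (F1), it is the image of $F$ under a product of reflections in classes of square $-2$.

These reflections act trivially on $\NS(Y)^\vee/\NS(Y)$, and $F/\delta$ belongs to $\NS(Y)^\vee$. It follows that $G-F\in\delta\NS(Y)$. The coefficient of $H$ gives $e=1$. The coefficient of $F$ then gives $a\equiv-1\pmod\delta$.
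\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:second}]
If $[X]=n[Y]$ in $\Sha(J)$ with $n\geq1$, the map $y\mapsto ny$ from $Y$ to its relative $\Pic^n$ is finite and surjective over the smooth fibres. So it is enough to find a torsor with two fibrations whose class has $[X]$ as a multiple.

If the order of $[X]$ has a prime factor $\ell\geq5$, put $Y=X$. Otherwise, (F2) provides $\alpha\in\Sha(J)$ of prime order $\ell\geq5$, and we take $Y$ of class $[X]+\alpha$. In both cases $[X]$ is a multiple of $[Y]$, and $\ell$ divides the index $\delta$ of $Y$. Choose $m$ prime to $\delta$ with $m\equiv2\pmod\ell$, and let $Y'$ have class $m[Y]$. Then $[X]$ is also a multiple of $[Y']$.

Let $H\in\NS(Y)$ satisfy $H\cdot F=\delta$, and put $a=H^2/2$ and $v=(0,F,m)$. By (F3), $\NS(Y')$ is isometric to $v^\perp/\ZZ v$, and the fibre class of $Y'$ corresponds to $\pm(0,0,1)$. A vector $(r,c,s)\in v^\perp$ satisfies $c\cdot F=rm$, so $\delta$ divides $r$. The vector $(\delta,mH,0)$ belongs to $v^\perp$. Hence $Y'$ has index $\delta$, and it carries a class of fibre degree $\delta$ and of square $2m^2a$.

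If $Y$ and $Y'$ both had only one fibration, Lemma~\ref{lem:unique} would give $a\equiv-1$ and $4a\equiv-1$ modulo $\ell$. This is impossible, since $\ell\geq5$.
\end{proof}

\section{The group generated by the rational multisections}\label{sec:rank}

Let $Y$ be a K3 surface with two distinct fibrations $f$ and $g$, of fibre classes $F$ and $G$. A $\Kb$-point of the generic fibre of a fibration lies on a unique multisection. We call the point \emph{admissible} if this multisection is a rational curve. The Galois conjugates of an admissible point are admissible.

\begin{thm}\label{thm:rank}
Suppose that $g$ is of type I or II. Then the points $\theta_g(Z)$, where $Z$ is admissible for $g$, generate a group of infinite rank.
\end{thm}

In the first subsection we use $f$ to construct rational curves $R$ such that $R\cdot G$ has a large prime factor. In the second we show that the conjugate points on such a curve generate a group of large rank.

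\subsection{Degrees of rational multisections}

\begin{lem}\label{lem:nontorsion}
There is a point $Z$, admissible for $f$, such that $\theta_f(Z)$ has infinite order.
\end{lem}

\begin{proof}
By the theorem of Tayou \cite{Ta}, a K3 surface with a genus one fibration in characteristic different from $2$ and $3$ contains infinitely many rational curves. All but finitely many of them are multisections of $f$. Since $\theta_f$ has finite fibres, it suffices to show that only finitely many torsion points of $J_\eta(\Kb)$ are defined over extensions $L/K$ with $L$ a rational function field.

In type I, the torsion of $J_\eta(L)$ has bounded order, by the theorem of Cox and Parry \cite{CP}. In the other types, the torsion subgroup of $J_\eta(\Kb)$ is $E_0(k)$, on which $\Gal(K)$ acts through $\mu$. All but finitely many points have trivial stabilizer in $\mu$. The field of definition of such a point contains $k(C)$, so it is not contained in a rational field.
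\end{proof}

\begin{lem}\label{lem:degrees}
The integers $R\cdot G$, where $R$ is a rational multisection of $g$, have arbitrarily large prime factors.
\end{lem}

\begin{proof}
Let $Z$ be given by Lemma~\ref{lem:nontorsion}, let $R$ be the rational curve containing it, and put $L=k(R)$. Each $L$-point $x$ of the generic fibre of $f$ defines a morphism $\PP^1\to Y$. The function $x\mapsto\deg x^*G$ is a Weil height for a divisor of degree $F\cdot G>0$. Let $n_a$ be its value at the point $Z+a\theta_f(Z)$, for $a\geq 1$. By the theorem of N\'eron and Tate,
\[
n_a=ca^2+O(a).
\]
We have $c>0$, because $\theta_f(Z)$ has infinite order and is defined over a global field.

It follows that each value is taken by a bounded number of the $n_a$. So the sequence has $\gg\sqrt A$ distinct positive values below $A$. For fixed $B$, only $O((\log A)^B)$ integers below $A$ have all their prime factors at most $B$. Hence the positive $n_a$ have arbitrarily large prime factors.

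Finally, $n_a$ is the product of $R_a\cdot G$ by the degree of $\PP^1\to R_a$, where $R_a$ is formed with respect to $f$. This degree divides $R\cdot F$.
\end{proof}

\subsection{The conjugates of an admissible point}

In this subsection $J_\eta$ and $\theta$ refer to $g$.

\begin{lem}\label{lem:genus}
Suppose that $g$ is of type I or II. For each $c\geq1$, the following holds for all sufficiently large primes $\ell$. Let $K'/K$ be a separable extension of degree at most $c$ and of genus $0$. Let $z\in J_\eta(\Kb)$ be such that $\Gal(K')$ fixes $\ell z$ but not $z$. Then the separable extension $L/K'$ defined by the stabilizer of $z$ has positive genus.
\end{lem}

\begin{proof}
Suppose that $L$ has genus $0$. The group $\Gal(K')$ acts by affine transformations on the plane $z+J_\eta[\ell]$. Let $\Omega$ be the orbit of $z$, and put $n=\#\Omega=[L:K']$. For a place $v$ of $K'$, put $e_v=\infty$ if $j$ has a pole at $v$. Otherwise let $e_v\in\{1,2,3,4,6\}$ be the order of the inertia group acting on $J_\eta[\ell]$. At most $24c$ places have $e_v>1$.

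\emph{The size of the orbit.} In type I, the image of $\Gal(K)$ in $\Aut J_\eta[\ell]$ is $\SL_2(\FF_\ell)$ for large $\ell$, by Igusa's theorem \cite{Ig1}. This group is generated by its elements of order $\ell$, so it is also the image of $\Gal(K')$ when $\ell>c$. If the affine image contains a nontrivial translation, it contains all translations. If it does not, the element above $-1$ is central, its unique fixed point is fixed by the whole group, and $\Omega$ is the complement of that point. In both cases $n\geq\ell^2-1$.

In type II, put $K''=K'k(C)$. This field has genus at least $2$. If the affine image contained no nontrivial translation, it would be isomorphic to $\Gal(K''/K')$ and would act freely outside one fixed point. We would then have $L=K''$, which is excluded. So $n\geq\ell$.

\emph{A lower bound.} We claim that $\sum_v(1-1/e_v)>2$. In type II this is the Riemann--Hurwitz formula for $K''/K'$. In type I, some $e_v$ is infinite. If the sum were at most $2$, then either at most two places would have $e_v>1$, or these numbers would be $(\infty,2,2)$. The extension $K'(J_\eta[\ell])$ is tame because $p\geq5$. Its group $\SL_2(\FF_\ell)$ would then be cyclic or generated by two involutions, which is false. Since all the terms are multiples of $1/12$, we obtain
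\begin{equation}\label{eq:hyp}
\sum_v\Bigl(1-\frac1{e_v}\Bigr)\geq2+\frac1{12}.
\end{equation}

\emph{An upper bound.} Let $c_v$ be the number of orbits of the inertia group at $v$ on $\Omega$. Suppose that $1<e_v<\infty$. If inertia contains a nontrivial translation, all its orbits have at least $\ell$ elements. Otherwise it acts through a group of order $e_v$, freely outside one point. So $c_v\leq1+n/e_v$.

Suppose that $e_v=\infty$. The pole of $j$ has order at most $24c<\ell$. By the theory of the Tate curve, inertia contains an element whose linear part is unipotent and nontrivial. The order of this element is a power of $\ell$, and it has at most $\ell$ fixed points. So $c_v\leq2\ell$.

In both cases $c_v/n\leq1/e_v+3/\ell$. The Riemann--Hurwitz formula for $L/K'$ gives $\sum_v(n-c_v)\leq2n-2$. Therefore $\sum_v(1-1/e_v)<2+72c/\ell$, which contradicts \eqref{eq:hyp} for large $\ell$.
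\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
Suppose that these points span a finite-dimensional subspace of $J_\eta(\Kb)\otimes\QQ$. Then $\Gal(K)$ acts on this subspace through a finite group, of order $c$ say.

Let $R$ be a rational multisection of $g$, let $Z$ be a $\Kb$-point of the generic fibre lying on $R$, and put $Q=\theta(Z)$. Let $K'/K$ be the separable extension defined by the stabilizer of $Q$ modulo torsion. It has degree at most $c$. It is contained in $k(R)$, so it has genus $0$. Let $M\geq1$ be the least integer such that $\Gal(K')$ fixes $MQ$.

Let $\ell$ be a prime factor of $M$. Then $z=(M/\ell)Q$ satisfies the hypothesis of Lemma~\ref{lem:genus}, and the corresponding field $L$ is contained in $k(R)$. By L\"uroth's theorem, $\ell$ is therefore bounded independently of $R$.

Now $R\cdot G$ is the product of four integers:
\begin{itemize}
\item the inseparable degree of $k(R)/K$, which is a power of $p$;
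\item the index of the stabilizer of $Z$ in that of $Q$, which is at most $\deg\theta$;
\item the degree $[K':K]\leq c$;
\item the size of the orbit of $Q$ under $\Gal(K')$, which divides the order of the affine group of $J_\eta[M]$.
\end{itemize}
The prime factors of the last one divide $\ell(\ell^2-1)$ for some prime $\ell\mid M$. So the prime factors of $R\cdot G$ are bounded. This contradicts Lemma~\ref{lem:degrees}.
\end{proof}

\section{Primitive points in a family of elliptic curves}\label{sec:prim}

This section does not involve K3 surfaces. Let $T$ be a smooth connected curve over $k$ and let $E\to T$ be an elliptic scheme. We assume that we are in one of the following cases:
\begin{itemize}
\item[(a)] the $j$-invariant of $E$ is not constant, and $\cO=\ZZ$;
\item[(b)] $E=E_0\times T$, and $\cO\subset\End(E_0)$ is an imaginary quadratic order.
\end{itemize}
The group $V=E(T)\otimes\QQ$ is a vector space over the division algebra $\cD=\End(E)\otimes\QQ$. Let $E_1$ be an elliptic curve over $k$ and let $u:T\to E_1$ be a nonconstant morphism. In case (a) put $V_u=0$. In case (b) let $V_u\subset V$ be spanned by the $h\circ u$ with $h\in\Hom(E_1,E_0)$. We have $\dim_\cD V_u\leq1$.

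\begin{thm}\label{thm:prim}
Let $Q_1,\dots,Q_r\in E(T)$ be $\cD$-linearly independent in $V$, and let $y_1,\dots,y_r\in E(T)$ be $\cD$-linearly independent in $V/V_u$. For every $N\geq1$ there is a point $\tau\in T(k)$ such that
\begin{enumerate}
\item the order of $u(\tau)$ is prime to $N$;
\item $y_i(\tau)\in N\cO\cdot Q_i(\tau)$ for all $i$, with at most $190$ exceptions.
\end{enumerate}
\end{thm}

\begin{rem}
The value $190$ has no importance. What matters is that it does not depend on $r$.
\end{rem}

We put $A=E_1\times E^r$ and $y=(u,y_1,\dots,y_r)\in A(T)$. In case (a) we shrink $T$ so that all the fibres of $E$ are ordinary. We choose a finite field $\FF_q$ over which all the data are defined, and we write $T_0$ for the model of $T$. We will first make the order of $y(\tau)$ prime to the small primes, and then make the $Q_i(\tau)$ generate at the other primes.

\subsection{The small primes}

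We say that a morphism from $T$ to an abelian variety $A_0$ over $k$ \emph{generates} $A_0$ if its image lies in no translate of a proper abelian subvariety. The Jacobian of the smooth completion of $T$ then maps onto $A_0$. Hence
\begin{equation}\label{eq:open}
\pi_1(T)\longrightarrow\prod_{\ell}T_\ell A_0\quad\text{has open image,}
\end{equation}
where the product is over all primes.

In case (b), $y$ generates $E_1\times E_0^r$. Indeed, otherwise a nonzero homomorphism to $E_0$ or to $E_1$ would be constant on $y(T)$. Constant points have finite order, so this would contradict the independence of the $y_i$ modulo $V_u$, or the fact that $u$ is nonconstant. In the same way, $(Q_1,\dots,Q_r)$ generates $E_0^r$.

\begin{lem}\label{lem:small}
Suppose that $(A,y)$ is as in case (a), or that $A$ is any constant abelian variety and $y:T\to A$ generates it. Let $B\geq p$. Then there is a connected \'etale Galois cover $S\to T$, whose degree has no prime factor greater than $B$, with the following property. For infinitely many $n$, this cover has a model $S_n$ over $\FF_{q^n}$ such that the order of $y(\tau)$ has no prime factor $\ell\leq B$ whenever $\tau$ is the image of a point of $S_n(\FF_{q^n})$.
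\end{lem}

\begin{proof}
Call a positive integer \emph{small} if all its prime factors are at most $B$. Let $\Lambda=\prod_{\ell\leq B}T_\ell A$, taken at a geometric generic point of $T$. Let $\cP$ be the inverse limit, over the small integers $M$, of the sets of geometric points $z$ with $Mz=y$. It is a torsor under $\Lambda$. The $p$-rank of $A$ is constant, so $\pi_1(T_0)$ acts on $\cP$ by affine transformations. Let $\Pi$ be its image, and let $D\subset\Lambda$ be the group of translations in $\Pi$.

For $\tau\in T_0(\FF_{q^n})$, the element $\Frob_\tau$ has a fixed point in $\cP$ if and only if $y(\tau)$ is divisible by every small integer in $A_\tau(\FF_{q^n})$. This means that its order has no prime factor $\ell\leq B$.

\emph{Step 1: $D$ is open in $\Lambda$.} In the constant case this follows from \eqref{eq:open}. In case (a) we use the usual argument of Kummer theory (cf.\ \cite{Ri}).

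The group $\pi_1(T)$ acts trivially on the Tate modules of $E_1$. By Igusa's theorems \cite{Ig1,Ig2}, it acts on those of $E$ through an open subgroup of
\[
\ZZ_p^\times\times\prod_{\ell\leq B,\ \ell\neq p}\SL_2(\ZZ_\ell).
\]
Take a sufficiently divisible power of a Frobenius element, and multiply it by a suitable element of $\pi_1(T)$. We obtain $\gamma\in\Pi$ whose linear part $\lambda$ acts on $T_\ell E$, for $\ell\neq p$, as a scalar $q^m$ with $m\geq1$. On $T_pE$ and on the Tate modules of $E_1$ it acts as that power of Frobenius. Thus $\lambda$ commutes with all linear parts and does not have the eigenvalue $1$.

Let $z_0$ be the unique fixed point of $\gamma$ in the affine space under $\Lambda\otimes\QQ$ deduced from $\cP$. For $h\in\Pi$, the commutator $h\gamma h^{-1}\gamma^{-1}$ is the translation by $(1-\lambda)(hz_0-z_0)$. Hence
\begin{equation}\label{eq:cocycle}
hz_0-z_0\in D\otimes\QQ\qquad\text{for all }h\in\Pi.
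\end{equation}

Suppose that $D$ is not open. Then, for some $\ell\leq B$, its $\ell$-component spans a proper $\pi_1(T)$-stable subspace of $V_\ell E_1\oplus(V_\ell E)^r$. The representation $V_\ell E_1$ is trivial, while $V_\ell E$ is nontrivial and absolutely irreducible. So this subspace is killed by a nonzero linear form on $V_\ell E_1$, or by a map $(v_i)\mapsto\sum c_iv_i$ with $c_i\in\QQ_\ell$ not all zero.

In the first case, \eqref{eq:cocycle} contradicts \eqref{eq:open} applied to $u$. In the second case, let $K_0$ be the perfect closure of $\FF_q(T_0)$. By \eqref{eq:cocycle}, the element $\sum y_i\otimes c_i$ is in the kernel of the Kummer map
\[
E(K_0)\otimes\QQ_\ell\longrightarrow H^1(K_0,V_\ell E).
\]
Since $j$ is not constant, $E(K_0)$ is finitely generated, by a theorem of Ghioca \cite{Gh}. The Kummer map is therefore injective, also for $\ell=p$. This contradicts the independence of the $y_i$.

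\emph{Step 2: an open set of elements with a fixed point.} Let $\phi\in\Pi$ be a Frobenius element and let $z\in\cP$. For $m$ sufficiently divisible, $\phi^mz-z$ lies in the open group $D$. Composing $\phi^m$ with a translation, we get $\gamma_1\in\Pi$ which fixes $z$ and whose linear part $\lambda_1$ does not have the eigenvalue $1$.

Choose a small integer $M$, divisible by all the primes $\ell\leq B$, such that $M\Lambda\subset(\lambda_1-1)\Lambda$. Take $z$ as origin. Let $v\mapsto\lambda' v+b$ be an element of $\Pi$ which agrees with $\gamma_1$ on $\cP/M^2\Lambda$. By Nakayama's lemma, $(\lambda'-1)\Lambda=(\lambda_1-1)\Lambda$, and this group contains $b$. So the element has a fixed point in $\cP$.

\emph{Step 3: the cover.} Let $S\to T$ be the Galois cover defined by the action of $\pi_1(T)$ on $\cP/M^2\Lambda$. Each prime factor of its degree divides $\ell(\ell^2-1)$ for some prime $\ell\leq B$, so it is at most $B$. For $n$ in an infinite arithmetic progression, the class of $\gamma_1$ lies in the Frobenius coset over $\FF_{q^n}$. Let $S_n$ be the twist of $S$ by this class (Lemma~\ref{lem:cheb}). Its rational points lie above points $\tau$ such that $\Frob_\tau$ is conjugate to $\gamma_1$ on $\cP/M^2\Lambda$. We conclude by Step~2.
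\end{proof}

In the next two subsections we choose $B\geq\max(N,p)$ and apply Lemma~\ref{lem:small}. We write $x=q^n$ and let $n$ tend to infinity through the values given by the lemma. The implied constants do not depend on $n$ or on $\ell$. By Weil's bound, $\#S_n(\FF_x)=x+O(\sqrt x)$.

Let $\tau$ be the image of a point of $S_n(\FF_x)$, and let $W_\tau$ be the product of the $\ell$-primary parts of $E_\tau(\FF_x)$ for $\ell>B$. The order of $u(\tau)$ is prime to $N$, and $y_i(\tau)\in W_\tau=NW_\tau$. The projection of $Q_i(\tau)$ to $W_\tau$ is a multiple of $Q_i(\tau)$. So it is enough to find $\tau$ such that
\begin{equation}\label{eq:goal}
\text{the projection of $Q_i(\tau)$ generates the $\cO$-module $W_\tau$}
\end{equation}
for all $i$ with at most $190$ exceptions.

\subsection{The case of a varying curve}

\begin{proof}[Proof of Theorem \ref{thm:prim} in case (a)]
For large $\ell$, the group $\pi_1(T)$ acts on the set $\{z:\ell z=Q_i\}$ through the whole group $G_\ell=\FF_\ell^2\rtimes\SL_2(\FF_\ell)$. Indeed, the linear parts form $\SL_2(\FF_\ell)$ by Igusa's theorem. If there were no nontrivial translation there would be a fixed point, as in the proof of Lemma~\ref{lem:genus}. Then $Q_i$ would be divisible by $\ell$ in the finitely generated group $E(T)$, which happens for only finitely many $\ell$.

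We choose $B\geq\max(N,p,4r)$ such that this holds for all $\ell>B$ and all $i$. The group $G_\ell$ is generated by its elements of order $\ell$, and the degree of the Galois cover $S\to T$ is prime to $\ell$. Hence $\pi_1(S)$ also maps onto $G_\ell$ for $\ell>B$. The corresponding covers are tame because $p\geq5$. We now discard three sets of points of $S_n(\FF_x)$.

\emph{The primes $B<\ell\leq x^{1/10}$.} Write the action of $\Frob_\tau$ on $\{z:\ell z=Q_i\}$ as $v\mapsto\lambda v+b$. Here $\det\lambda=x$ in $\FF_\ell$. Kummer theory identifies $E_\tau(\FF_x)/\ell$ with the cokernel of $\lambda-1$, and $Q_i(\tau)$ with the class of $b$.

So $Q_i(\tau)$ fails to generate the $\ell$-primary part only if $\lambda=1$, or if $\lambda-1$ has rank one and $b$ is in its image. There are at most $\ell^2+(\ell^2+\ell)\ell$ such pairs $(\lambda,b)$. Since $\#G_\ell=\ell^3(\ell^2-1)$, their proportion is at most $2/\ell^2$. By Lemma~\ref{lem:cheb}, the number of points at which some $Q_i$ fails for one of these primes is at most
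\[
r\sum_{B<\ell\leq x^{1/10}}\Bigl(\frac{2x}{\ell^2}+O(\ell^3\sqrt x)\Bigr)\leq\frac x2+O(x^{9/10}).
\]

\emph{The noncyclic parts.} If the $\ell$-primary part of $E_\tau(\FF_x)$ is not cyclic, then $\Frob_\tau$ acts trivially on $E[\ell]$, and $\ell$ divides $x-1$. There are fewer than $10$ such primes $\ell>x^{1/10}$. By Lemma~\ref{lem:cheb}, applied with the group $\SL_2(\FF_\ell)$, each of them concerns $O(x/\ell^3+\sqrt x)=O(x^{7/10})$ points.

\emph{The small subgroups.} By Lemma~\ref{lem:GM}, there are $O(x^{99/100})$ points at which some $20$ of the $Q_i(\tau)$ generate a group of order at most $2x^{9/10}$.

For large $x$ there is a point of $S_n(\FF_x)$ outside these three sets. Let $\tau$ be its image. The group $E_\tau(\FF_x)$ has order at most $2x$, so this order has at most $10$ prime factors $\ell>x^{1/10}$. For each of them the $\ell$-primary part is cyclic. The $Q_i(\tau)$ which fail to generate it lie in the unique subgroup of index $\ell$, whose order is at most $2x^{9/10}$. So there are at most $19$ of them. This proves \eqref{eq:goal} with at most $190$ exceptions.
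\end{proof}

\subsection{The case of a constant curve}

\begin{proof}[Proof of Theorem \ref{thm:prim} in case (b)]
Put $Q=(Q_1,\dots,Q_r)$. We choose $B$ greater than $N$, than $p$, than the conductor of $\cO$, and than the index of the image of \eqref{eq:open} for $Q:T\to E_0^r$. Then $\pi_1(S)$ maps onto $\prod_{\ell>B}T_\ell E_0^r$.

The module $W=W_\tau$ does not depend on $\tau$. For $\ell>B$, the module $T_\ell E_0$ is free of rank one over $\cO\otimes\ZZ_\ell$, and the $\ell$-primary part of $W$ is a quotient of it. So $W\simeq\cO/\mathfrak a$ for an ideal $\mathfrak a$ prime to the conductor. Let $w$ be the number of maximal ideals containing $\mathfrak a$. It is at most twice the number of prime factors of $\#W$, so $2^w=x^{o(1)}$.

By inclusion and exclusion, the indicator function of the generators of $W$ is a signed sum of $2^w$ indicator functions of subgroups. The absolute values of its Fourier coefficients therefore have sum at most $2^w$. Its mean value is at least $2^{-w}$.

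Let $\chi$ be a nontrivial character of $W^r$, viewed as a character of $E_0(\FF_x)^r$. The Lang isogeny attaches to $\chi$ a local system of rank one on $E_0^r$. Its pull-back to $S_n$ is geometrically nontrivial, and it is unramified on the smooth completion. Weil's bound gives
\[
\sum_{s\in S_n(\FF_x)}\chi(Q(s))=O(\sqrt x),
\]
uniformly in $\chi$. The number of points at which \eqref{eq:goal} holds for all $i$ is thus at least
\[
2^{-rw}\bigl(x+O(\sqrt x)\bigr)-O(2^{rw}\sqrt x),
\]
and this is positive for large $x$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We first treat the surfaces with two fibrations.

\begin{prop}\label{prop:two}
Let $Y$ be a K3 surface with two distinct fibrations $f$ and $g$. Then every finite subset $\{x_1,\dots,x_s\}$ of $U_f$ is contained in a rational curve.
\end{prop}

Let $N_0$ be as in Lemma~\ref{lem:move}, applied to $f$. It is enough to find points $u_j$ of order prime to $N_0$ such that the $x_j+u_j$ lie on one rational curve.

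\subsection{Types I and II}

\begin{proof}[Proof of Proposition \ref{prop:two} when $g$ is of type I or II]
In this proof $K$, $\cO$, $d$, $\theta$ and the maps $\varphi_a$ refer to $g$. We put $\cD=\QQ$ in type I and $\cD=\End(E_0)\otimes\QQ$ in type II. Let $r=192s+1$. By Theorem~\ref{thm:rank} there are admissible points $Z_1,\dots,Z_r$ such that the $Q_i=\theta(Z_i)$ are $\cD$-linearly independent modulo torsion. Let $R^i$ be the rational curve containing $Z_i$.

We construct, by induction on $j\in\{0,\dots,s\}$, the following data:
\begin{itemize}
\item a set $I_j$ of at least $r-192j$ indices, and elements $a_i\in\cO$ for $i\in I_j$;
\item a positive multiple $N_j$ of $N_0$;
\item points $u_1,\dots,u_j$ of order prime to $N_0$.
\end{itemize}
We require that, for every $i\in I_j$ and every $a\in a_i+N_j\cO$, the curve $R^i_a$ contain $x_1+u_1,\dots,x_j+u_j$. For $j=0$ we take all the indices and $a_i=0$. For $j=s$ the set $I_s$ is not empty, and the proposition follows.

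Suppose that the data are given for some $j<s$. Let $E_1$ be the fibre of $f$ through $x_{j+1}$, with this point as origin. It is a multisection of $g$. An embedding of $k(E_1)$ in $\Kb$ over $K$ gives a point $P$ of the generic fibre of $g$.

Choose a finite extension of $K$ over which $P$ and the $Z_i$ are defined, and which contains $k(C)$ in type II. Let $T$ be the corresponding smooth curve, from which we remove the points above the singular fibres of $g$. The inclusion $k(E_1)\subset k(T)$ gives a nonconstant morphism $u:T\to E_1$, and $P(\tau)=x_{j+1}+u(\tau)$. Let $E\to T$ be the pull-back of $\cJ_g$. For $i\in I_j$ put
\[
y_i=(P-Z_i)-a_iQ_i\in E(T),\qquad\text{so that}\qquad dy_i=\theta(P)-(1+da_i)Q_i .
\]

The subspace $\cD\,\theta(P)+V_u$ has dimension at most $2$. After removing at most two indices, the $Q_i$ are independent modulo this subspace. We have $1+da_i\neq0$ because $d\geq2$. The remaining $y_i$ are therefore independent modulo $V_u$.

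We apply Theorem~\ref{thm:prim} with $N=N_j$, and we remove at most $190$ more indices. This leaves a set $I_{j+1}$ and gives a point $\tau$. The order of $u_{j+1}=u(\tau)$ is prime to $N_0$. For $i\in I_{j+1}$ we have $y_i(\tau)=N_jb_iQ_i(\tau)$ with $b_i\in\cO$. By \eqref{eq:phi}, this means that
\[
\varphi_{a_i+N_jb_i}\bigl(Z_i(\tau)\bigr)=P(\tau)=x_{j+1}+u_{j+1}.
\]
We replace $a_i$ by $a_i+N_jb_i$, and we take for $N_{j+1}$ a positive multiple of $N_j$ which kills all the $Q_i(\tau)$. This completes the induction.
\end{proof}

\subsection{Type III}

This case reduces to the argument of \cite{BT05}.

\begin{lem}\label{lem:abelian}
Suppose that $g$ is of type III. Then there exist
\begin{enumerate}
\item an abelian surface $A$ and a finite group $\mu'$ of automorphisms of $(A,0)$;
\item a $\mu'$-invariant finite surjective morphism $\psi$ from an open subset of $A$ to $U_g$;
\item a smooth projective curve $T$ with an action of $\mu'$, such that $T/\mu'$ is rational, and an equivariant morphism $\iota:T\to A$ which generates $A$.
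\end{enumerate}
\end{lem}

\begin{proof}
Let $A'\to C$ be the relatively minimal model of the pull-back of $g$. Since $g$ has no multiple fibre, $A'$ is \'etale locally a product, and it is a torsor under $E_0$. Its canonical bundle is trivial and its Euler number is zero. As $p\geq5$, it is an abelian surface. The group $\mu$ acts on $A'$, and $U_g$ is the quotient of an open subset on which the action is free.

A generator $\gamma$ of $\mu$ fixes a point of $C$. It also fixes a point of the fibre above it, because its linear part on that fibre is nontrivial. We take these points as origins. Poincar\'e's reducibility theorem gives an equivariant isogeny $A=E_0\times C\to A'$, and hence $\psi$. The automorphism $\gamma$ preserves the $2$-form pulled back from $Y$ to $A'$. So it acts on the tangent lines of $E_0$ and $C$ by inverse roots of unity, of order $\#\mu$.

If $\#\mu$ is even, take $\mu'=\{\pm1\}$. Write the two curves as $y^2=x(x-1)(x-\lambda)$ and $y'^2=x(x-1)(x-\lambda')$ with $\lambda\neq\lambda'$, which is possible for $p\geq5$. Let $T$ be the normalization of their fibre product over the $x$-line. Its quotient by $\mu'$ is the conic $w^2=(x-\lambda)(x-\lambda')$.

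If $\#\mu=3$, take $\mu'=\mu$. Both curves are isomorphic to $y^2=x^3+1$. Let $T$ be the curve $y^2=x^6+1$, on which the cube roots of unity act by multiplication on $x$. The quotient is a conic. We put
\[
\iota(x,y)=\bigl((x^2,y),(x^{-2},x^{-3}y)\bigr).
\]

In both cases the two components of $\iota$ are nonconstant, and an involution of $T$ fixes one of them and changes the sign of the other. Hence $\iota$ generates $A$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:two} when $g$ is of type III]
A smooth fibre of $f$ has only finitely many points outside $U_g$. We can therefore choose the $u_j$, of order prime to $N_0$, so that $x_j+u_j=\psi(z_j)$ with $z_j\in A$. Let $N\geq 2$ kill all the $z_j$.

Lemma~\ref{lem:small}, applied to $\iota-z_j$, gives $\tau_j\in T$ such that $\iota(\tau_j)-z_j$ has order prime to $N$. Choose $m\equiv1\pmod N$ which kills these $s$ points. Then $m\,\iota(\tau_j)=z_j$ for all $j$. The rational map $\psi\circ m\iota$ is nonconstant and factors through $T/\mu'$. The closure of its image is a rational curve containing all the $x_j+u_j$.
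\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $U_{f'}\to U_f$ be given by Proposition~\ref{prop:second}. A nonempty finite subset of $U_f$ lifts to $U_{f'}$. By Proposition~\ref{prop:two}, the lift lies on a rational curve of $Y$. This curve is a multisection of $f'$, so the closure of its image in $X$ is a rational curve. This proves (2). The singular fibres of $f$ are unions of rational curves, and (1) follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
By Meyer's theorem, an indefinite lattice of rank at least $5$ has a nonzero isotropic vector. So a K3 surface of Picard number at least $5$ has a fibration, by (F1). This covers the supersingular surfaces, whose Picard number is $22$. A rational multisection meets every singular fibre, and these fibres are connected. The assertion on chains therefore follows from Theorem~\ref{thm:main}(2). Finally, an Enriques surface is the image, under a finite morphism, of a K3 surface of Picard number at least $10$.
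\end{proof}

\section{Appendix: two counting lemmas}

The first lemma is the theorem of Chebotarev for curves, with the uniformity that we need. Let $S$ be a smooth geometrically connected curve over $\FF_x$. Let $\rho$ be a continuous homomorphism from $\pi_1(S)$ to a finite group, and let $G$ be the image of $\pi_1(S_k)$. The \emph{Frobenius coset} $\Phi$ is the image of the set of elements of degree one.

\begin{lem}\label{lem:cheb}
\begin{enumerate}
\item For $\gamma\in\Phi$, the $G$-cover of $S_k$ defined by $\rho$ has a model $S_\gamma$ over $\FF_x$, called its \emph{twist by $\gamma$}, whose rational points lie exactly above the points $s\in S(\FF_x)$ such that $\rho(\Frob_s)$ is $G$-conjugate to $\gamma$.
\item Suppose that this cover is tame, and let $\cC\subset\Phi$ be stable under conjugation by $G$. Then
\[
\#\{s\in S(\FF_x):\rho(\Frob_s)\in\cC\}=\frac{\#\cC}{\#G}\,x+O(\#\cC\,\sqrt x),
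\]
where the constant depends only on the Euler characteristic of $S_k$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $S_\gamma$ correspond to the set $G$ with the action $\sigma\cdot h=\rho(\sigma)h\gamma^{-\deg\sigma}$ of $\pi_1(S)$. Its rational points above $s$ correspond to the elements $h$ such that $h^{-1}\rho(\Frob_s)h=\gamma$. This gives (1). It also shows that $\sum_{\gamma\in\cC}\#S_\gamma(\FF_x)$ is $\#G$ times the number to be estimated in (2).

Each $S_\gamma$ is geometrically connected. By tameness, its Euler characteristic is $\#G$ times that of $S_k$. Weil's bound gives $\#S_\gamma(\FF_x)=x+O(\#G\,\sqrt x)$.
\end{proof}

The second lemma is the function field form of a lemma of Gupta and Murty \cite{GM86} (see also \cite{HV}).

\begin{lem}\label{lem:GM}
Let $Q_1,\dots,Q_s$ be $\ZZ$-linearly independent sections of an elliptic scheme over a smooth connected curve $T/k$. For $M\geq1$, there are $O(M^{1+2/s})$ points $\tau\in T(k)$ at which the $Q_i(\tau)$ generate a group of order at most $M$.
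\end{lem}

\begin{proof}
There are more than $M$ combinations $\sum m_iQ_i$ with $0\leq m_i\leq M^{1/s}$. At such a point $\tau$, two of them take the same value. So $\tau$ is a zero of one of the $O(M)$ nonzero sections $\sum m_iQ_i$ with $|m_i|\leq M^{1/s}$. Each of these sections has height $O(M^{2/s})$, and therefore $O(M^{2/s})$ zeros.
\end{proof}

\begin{thebibliography}{GM86}

\bibitem[Ar]{Ar} M.~Artin, \emph{Supersingular K3 surfaces}, Ann. Sci. \'Ecole Norm. Sup. (4) 7 (1974).

\bibitem[BL]{BL} D.~Bragg and M.~Lieblich, \emph{Perfect points on curves of genus one and consequences for supersingular K3 surfaces}, Compos. Math. 158 (2022).

\bibitem[BT98]{BT98} F.~Bogomolov and Yu.~Tschinkel, \emph{Density of rational points on Enriques surfaces}, Math. Res. Lett. 5 (1998).

\bibitem[BT00]{BT00} F.~Bogomolov and Yu.~Tschinkel, \emph{Density of rational points on elliptic K3 surfaces}, Asian J. Math. 4 (2000).

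\bibitem[BT05]{BT05} F.~Bogomolov and Yu.~Tschinkel, \emph{Rational curves and points on K3 surfaces}, Amer. J. Math. 127 (2005).

\bibitem[CD]{CD} F.~Cossec and I.~Dolgachev, \emph{Enriques surfaces I}, Progr. Math. 76, Birkh\"auser, 1989.

\bibitem[CGL]{CGL} X.~Chen, F.~Gounelas and C.~Liedtke, \emph{Curves on K3 surfaces}, Duke Math. J. 171 (2022).

\bibitem[CP]{CP} D.~Cox and W.~Parry, \emph{Torsion in elliptic curves over $k(t)$}, Compositio Math. 41 (1980).

\bibitem[Gh]{Gh} D.~Ghioca, \emph{Elliptic curves over the perfect closure of a function field}, Canad. Math. Bull. 53 (2010).

\bibitem[GM84]{GM84} R.~Gupta and M.~R.~Murty, \emph{A remark on Artin's conjecture}, Invent. Math. 78 (1984).

\bibitem[GM86]{GM86} R.~Gupta and M.~R.~Murty, \emph{Primitive points on elliptic curves}, Compositio Math. 58 (1986).

\bibitem[HB]{HB} D.~R.~Heath-Brown, \emph{Artin's conjecture for primitive roots}, Quart. J. Math. Oxford (2) 37 (1986).

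\bibitem[Hu]{Hu} D.~Huybrechts, \emph{Lectures on K3 surfaces}, Cambridge Univ. Press, 2016.

\bibitem[HV]{HV} C.~Hall and J.~F.~Voloch, \emph{Towards Lang--Trotter for elliptic curves over function fields}, Pure Appl. Math. Q. 2 (2006).

\bibitem[Ig1]{Ig1} J.~Igusa, \emph{Fibre systems of Jacobian varieties III}, Amer. J. Math. 81 (1959).

\bibitem[Ig2]{Ig2} J.~Igusa, \emph{On the algebraic theory of elliptic modular functions}, J. Math. Soc. Japan 20 (1968).

\bibitem[LO]{LO} M.~Lieblich and M.~Olsson, \emph{Fourier--Mukai partners of K3 surfaces in positive characteristic}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) 48 (2015).

\bibitem[LT]{LT} S.~Lang and H.~Trotter, \emph{Primitive points on elliptic curves}, Bull. Amer. Math. Soc. 83 (1977).

\bibitem[Mi]{Mi} J.~S.~Milne, \emph{Duality in the flat cohomology of a surface}, Ann. Sci. \'Ecole Norm. Sup. (4) 9 (1976).

\bibitem[Po]{Po} B.~Poonen, \emph{Multiples of subvarieties in algebraic groups over finite fields}, Int. Math. Res. Not. (2005).

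\bibitem[Ri]{Ri} K.~Ribet, \emph{Kummer theory on extensions of abelian varieties by tori}, Duke Math. J. 46 (1979).

\bibitem[Sh]{Sh} T.~Shioda, \emph{Some results on unirationality of algebraic surfaces}, Math. Ann. 230 (1977).

\bibitem[Ta]{Ta} S.~Tayou, \emph{Rational curves on elliptic K3 surfaces}, Math. Res. Lett. 27 (2020).

\end{thebibliography}

\end{document}
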